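\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\el}{\ell_{\C}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\inte}{int}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title[Translation lengths, normal subgroups and fixed homology]{Minimal asymptotic translation lengths on the curve graph: normal subgroups and fixed homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a pseudo-Anosov element of any proper normal subgroup of $\Mod(S_g)$ has asymptotic translation length greater than $1/(720(g-1))$ on the curve graph. This extends the $1/g$ lower bound of Baik and Shin for the Torelli group and answers a question of Margalit. We also prove that the minimal asymptotic translation length among pseudo-Anosov elements fixing a $k$-dimensional subspace of homology is comparable to $(k+1)/g^2$ for all $0\le k\le 2g$, as conjectured by Baik, Kim and Wu. Finally, we show that all but finitely many monodromies in a fibered cone of a closed hyperbolic 3-manifold are normal generators.
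\end{abstract}
\maketitle

\section{Introduction}

Let $S=S_{g,n}$ denote the connected orientable surface with genus $g$ and $n$ punctures, where $3g-3+n\ge2$, and write $S_g=S_{g,0}$. The mapping class group $\Mod(S)$ acts isometrically on the \textit{curve graph} $\C(S)$, which has a vertex for each isotopy class of essential simple closed curves and an edge of length one for each disjoint pair. The \textit{asymptotic translation length} of $f\in\Mod(S)$ is
$$\el(f)=\lim_{j\to\infty}\frac{d_{\C}(\gamma,f^j(\gamma))}{j},$$
for any vertex $\gamma$. It is positive exactly when $f$ is pseudo-Anosov \cite{MM}. For $H<\Mod(S)$, let $L_{\C}(H)$ be the least value of $\el$ on the pseudo-Anosov elements of $H$. We write $A\asymp B$ when $A/B$ lies between two positive universal constants.

Gadre and Tsai \cite{GT} showed that $L_{\C}(\Mod(S_g))\asymp1/g^2$, while Baik and Shin \cite{BS} showed that the Torelli group $\I_g$ satisfies
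\begin{equation}\label{eq:BS}
L_{\C}(\I_g)\asymp 1/g .
\end{equation}
Margalit asked whether a lower bound of order $1/g$ holds for all proper normal subgroups \cite[Question 1.2]{BKSW}. The question is listed as open in the survey \cite{BK}. It is motivated by the theorem of Lanier and Margalit \cite{LM} that a pseudo-Anosov element with stretch factor less than $\sqrt2$ is a \textit{normal generator}, meaning that its normal closure is $\Mod(S_g)$. Our first theorem answers it.

\begin{thm}\label{thm:normal}
Let $g\ge2$. If a pseudo-Anosov element $f$ lies in a proper normal subgroup of $\Mod(S_g)$, then
$$\el(f)>\frac{1}{720(g-1)}.$$
\end{thm}
\noindent
By \eqref{eq:BS} the order $1/g$ is optimal, and $L_{\C}(H)\asymp1/g$ for every proper normal subgroup $H$ containing $\I_g$. This includes the congruence subgroups of all levels at least two.

The lower bound in \cite{BS} comes from the Lefschetz number, which we cannot control for a general normal subgroup. Instead we assign lengths to the edges of a triangulation of $S_g$, in such a way that if $\el(f)$ is small then $f$ hardly stretches the shortest noncontractible loops. The use of shortest loops to bound intersection numbers follows Farb--Leininger--Margalit \cite{FLM} and \cite{LM}, where the metric is the flat one.

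The two asymptotics above can also be compared through homology. For a field $\F$, let $\kappa(f;\F)$ be the dimension of the subspace of $H_1(S;\F)$ fixed pointwise by $f$. Let $L_{\C}(k,g)$ be the least value of $\el(f)$ over pseudo-Anosov $f\in\Mod(S_g)$ with $\kappa(f;\R)\ge k$. Agol, Leininger and Margalit \cite{ALM} proved that the corresponding minimum on Teichm\"uller space is comparable to $(k+1)/g$. For the curve graph, Baik, Kim and Wu \cite{BKW} proved
$$\frac{C}{g(2g-k+1)}\le L_{\C}(k,g)\le C'\,\frac{k+1}{g\log g},$$
and they obtained an upper bound of order $k/g^2$ along a sequence of pairs $(k,g)$. They conjectured that this is the true order \cite[Conjecture 1.3]{BKW}. We prove their conjecture, writing $k+1$ so as to include $k=0$.

\begin{thm}\label{thm:homology}
For $g\ge2$ and $0\le k\le 2g$, we have
$$L_{\C}(k,g)\asymp\frac{k+1}{g^2}.$$
\end{thm}
\noindent
The lower bound holds over every field and for punctured surfaces as well (Theorem \ref{thm:lower}). It rests on an inequality between the exponent of a primitive digraph and the number of vertices needed to meet all of its cycles. For the upper bound we modify the rotation examples of Penner \cite{Pen}.

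Our method also settles a conjecture of Baik, Kin, Shin and Wu \cite[Conjecture 1.3]{BKSW}, which again goes back to a question of Margalit. They proved it for classes in a two-dimensional rational subspace of $H^1(M)$.

\begin{thm}\label{thm:cone}
Let $M$ be a closed hyperbolic 3-manifold. For all but finitely many primitive integral classes in a fibered cone of $M$, the monodromy normally generates the mapping class group of the fiber.
\end{thm}

\section{Background}

\subsection{Veering triangulations}
Let $f\in\Mod(S)$ be pseudo-Anosov, and denote its pseudo-Anosov representative by the same letter. Let $\bar S$ be the surface with its punctures filled in, and let $P\subset\bar S$ consist of the punctures and the singularities. The invariant foliations define a flat structure for which $f$ is affine, stretching vertically and contracting horizontally. A \textit{saddle connection} is a straight segment that meets $P$ exactly in its endpoints. None is horizontal or vertical. Two saddle connections \textit{cross} if they meet transversely outside $P$.

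A \textit{rectangle} is a continuous map from a Euclidean rectangle $I\times J$ to $\bar S$ which, on the interior, is a local isometry to $\bar S\setminus P$ preserving the horizontal and vertical directions. If two overlapping rectangles are developed in the plane from a common interior point, the two maps agree on the whole intersection. A rectangle is \textit{maximal} if each side has a point of $P$ in its interior. A \textit{veering edge} is a saddle connection that is a diagonal of a rectangle.

We use Agol's veering triangulation \cite{Agol} in the form given by Gu\'eritaud \cite{Gue}; see also \cite[Sections 2 and 3]{MT}. Triangulations need not be simplicial.

\begin{thm}[Agol, Gu\'eritaud]\label{thm:veering}
There are an integer $V\ge1$ and triangulations $\T_i$ $(i\in\Z)$ of $\bar S$ by veering edges, with vertex set $P$, such that the following hold.
\begin{enumerate}
\item $f(\T_i)=\T_{i+V}$.
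\item $\T_{i+1}$ is obtained from $\T_i$ by one flip, called flip $i$. Its quadrilateral is spanned by the four points of $P$ on the sides of a maximal rectangle $Q_i$. The diagonal joining the vertical sides of $Q_i$ is replaced by the diagonal joining the horizontal sides.
\item For each veering edge $e$, the set $\{i: e\in\T_i\}$ is a nonempty finite interval of integers.
\end{enumerate}
\end{thm}

We put $\Sigma_t=\T_{tV}=f^t(\Sigma_0)$. Throughout, $m$ is the number of triangles of $\Sigma_0$, so there are $3m/2$ edges. By the Euler--Poincar\'e formula, at most $2|\chi(S)|$ points of $P$ are not punctures. Hence
\begin{equation}\label{eq:m}
m=2|\chi(\bar S\setminus P)|\le6|\chi(S)|.
\end{equation}

The next lemma comes from the rectangle hulls of Minsky and Taylor \cite{MT}. We include the argument.

\begin{lem}\label{lem:hull}
One can assign to each vertex $\gamma$ of $\C(S)$ a nonempty set $\mathcal E(\gamma)$ of veering edges so that $\mathcal E(f(\gamma))=f(\mathcal E(\gamma))$, and so that no edge of $\mathcal E(\gamma)$ crosses an edge of $\mathcal E(\gamma')$ when $i(\gamma,\gamma')=0$.
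\end{lem}

\begin{proof}
Each curve has a flat geodesic representative that is a concatenation of saddle connections, possibly through punctures, and such representatives of disjoint curves do not cross (see \cite[Section 2]{MT}). For an oriented saddle connection $\sigma$, let $Q(\sigma)$ be the largest rectangle having an initial segment of $\sigma$ as a diagonal. Its boundary contains a point of $P$ besides the initial corner, and the segment from that corner to any such point is a veering edge. Let $\mathcal E(\gamma)$ consist of all edges obtained in this way from the representatives of $\gamma$. This assignment is equivariant.

Suppose that edges $e_1,e_2$ obtained from $\sigma_1,\sigma_2$ cross. We show that $\sigma_1,\sigma_2$ cross. Develop from the crossing point, so that $e_a$ is a diagonal of $I_a\times J_a\subset I_a'\times J_a'=Q(\sigma_a)$. Neither rectangle $I_a\times J_a$ contains an endpoint of the other edge. After relabeling, this forces $I_2\subset\inte I_1$ and $J_1\subset\inte J_2$. The interiors of the $Q(\sigma_a)$ miss $P$, so $I_2'\subset I_1\subset I_1'$ and $J_1'\subset J_2\subset J_2'$. Hence the diagonals of $Q(\sigma_1)$ and $Q(\sigma_2)$ along $\sigma_1$ and $\sigma_2$ meet. They do not meet at a point of $P$, since in the plane that would be a common endpoint of $e_1$ and $e_2$. If they were parallel, the inclusions would make them equal, and they would meet at a point of $P$. So they cross.
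\end{proof}

\subsection{The well-suited curve criterion}
We detect normal generators using \cite[Lemmas 2.2--2.4]{LM}.

\begin{lem}[Lanier--Margalit]\label{lem:LM}
Let $g\ge3$. A pseudo-Anosov element $f\in\Mod(S_g)$ is a normal generator if some essential simple closed curve $c$ satisfies one of the following:
\begin{enumerate}
\item $i(c,f(c))=1$;
\item $c$ is nonseparating, $i(c,f(c))=0$, and $[f(c)]\ne\pm[c]$ in $H_1(S_g;\Z)$;
\item $c$ is separating and $i(c,f(c))\le2$.
\end{enumerate}
\end{lem}

\subsection{Primitive digraphs}
Digraphs may have loops and multiple arrows. Their walks, cycles, distances and diameters are directed. A finite digraph is \textit{primitive} if for some $E\ge1$ every ordered pair of vertices is joined by a walk of length exactly $E$. The least such $E$ is the \textit{exponent}, and every larger integer has the same property. With $m$ vertices, $E\le(m-1)^2+1$ by Wielandt's theorem \cite{Wie}. A \textit{feedback set} is a set of vertices that meets every cycle, loops included.

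The \textit{period} $p$ of a strongly connected digraph containing a cycle is the greatest common divisor of the lengths of its closed walks. Its vertices fall into $p$ classes which every walk visits in cyclic order, so each class is a feedback set.

\begin{lem}\label{lem:generate}
Let $v$ be a vertex of a strongly connected digraph $G$ of diameter $D$. Then $\pi_1(G,v)$ is generated by closed walks at $v$ of length at most $2D+1$.
\end{lem}

\begin{proof}
For each vertex $x$, choose shortest walks $p_x$ from $v$ to $x$ and $q_x$ from $x$ to $v$. The group is generated by the loops $p_x a p_y^{-1}=(p_x a q_y)(p_yq_y)^{-1}$, where $a$ is an arrow from $x$ to $y$.
\end{proof}

\section{Lower bound from the exponent}

We regard a triangle of $\T_i$ as carrying the index $i$. Its \textit{successors} in $\T_{i+1}$ are the two new triangles if flip $i$ destroys it; otherwise it is its own successor. The \textit{future} of a triangle $\Delta$ consists of $\Delta$ and its iterated successors. Its \textit{past} consists of the triangles having $\Delta$ in their future.

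Let $G$ be the digraph whose vertices are the triangles of $\Sigma_0$, with an arrow $\Delta\to\Delta'$ when the triangle $f(\Delta')$ of $\Sigma_1$ is in the future of $\Delta$. There is a walk of length $t$ from $\Delta$ to $\Delta'$ exactly when the triangle $f^t(\Delta')$ of $\Sigma_t$ is in the future of $\Delta$. Thus $G$ records first returns in the dual graph of the veering triangulation. Strenner \cite{Str} used that dual graph to compute translation lengths on the arc complex of $\bar S\setminus P$.

For a triangle $\Delta$ of $\Sigma_0$ and $i\ge0$, let $Y_i(\Delta)\subset\bar S$ be the union of the closed triangles of $\T_i$ in its future.

\begin{lem}\label{lem:growth}
The sets $Y_i=Y_i(\Delta)$ are nondecreasing, and $Y_i=\bar S$ for large $i$. At most $3m/2$ veering edges lie in the frontier of some $Y_i$.
\end{lem}

\begin{proof}
We have $Y_{i+1}=Y_i$ unless exactly one of the two triangles destroyed by flip $i$ lies in $Y_i$. In that case $Y_{i+1}$ is obtained by adding the other one, and the number of triangles in the future rises by one. Every edge is eventually flipped, so $Y_i$ cannot stabilize with nonempty frontier. Hence exactly $m-1$ triangles are added. Together with $\Delta$ they have disjoint interiors and cover $\bar S$, so they form a triangulation with $3m/2$ edges. Every $Y_i$ is a subcomplex of it.
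\end{proof}

In particular $G$ is primitive. We denote its exponent by $E$.

\begin{prop}\label{prop:criterion}
For every pseudo-Anosov $f\in\Mod(S)$, we have
$$\el(f)\ge\frac1{E+3m/2}.$$
\end{prop}

\begin{proof}
Suppose that $e$ is removed by flip $i<tV$ and that $e'$ is created by flip $j\ge(t+E)V$. We claim that $e$ and $e'$ cross.

Every triangle of $\Sigma_{t+E}$ is in the future of every triangle of $\Sigma_t$. So there are $i=i_0<\dots<i_r=j$ such that, for each $a<r$, some triangle created by flip $i_a$ is destroyed by flip $i_{a+1}$. Develop the rectangles $Q_{i_a}=I_a\times J_a$ successively along these triangles. The triangle shared by $Q_{i_a}$ and $Q_{i_{a+1}}$ spans the height of the first and the width of the second. Therefore $J_a\subset J_{a+1}$ and $I_{a+1}\subset I_a$. All the rectangles then contain $I_r\times J_0$, and their maps to $\bar S$ agree there. The edge $e$ joins the vertical sides of $I_0\times J_0$ and misses the horizontal sides. The edge $e'$ joins the horizontal sides of $I_r\times J_r$ and misses the vertical sides. They therefore cross in the interior of $I_r\times J_0$, proving the claim.

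For a veering edge $e$, let $t(e)$ be the least integer $t$ such that $e\notin\T_i$ for all $i\ge tV$. Then $t(f(e))=t(e)+1$. If $e'$ does not cross $e$, the claim and Theorem \ref{thm:veering}(3) show that $e'\in\Sigma_u$ whenever $t(e)+E\le u<t(e')$. The corresponding edges $f^{-u}(e')$ of $\Sigma_0$ have different slopes, so there are at most $3m/2$ of them. Thus
$$t(e')-t(e)\le E+3m/2 .$$
Now take a geodesic in $\C(S)$ from $\gamma$ to $f^j(\gamma)$. At each vertex choose an edge given by Lemma \ref{lem:hull}, using $e$ and $f^j(e)$ at the two ends. Summing the last inequality gives $j\le(E+3m/2)\,d_{\C}(\gamma,f^j(\gamma))$.
\end{proof}

\section{Lower bound for normal subgroups}\label{sec:normal}

In this section $S=S_g$ is closed. Let $\Gamma$ be the 1-skeleton of $\Sigma_0$. The \textit{depth} of an edge $e$ of $\Gamma$ is the largest $j\ge0$ such that $e$ belongs to all of $\Sigma_{-j},\dots,\Sigma_j$. Put $K=14/13$, and give each edge of depth $j$ the length $K^{-j}$. Let $s$ be the least length of a loop in $\Gamma$ that is noncontractible. Contractibility always refers to $S$.

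For a veering edge $e$, the integers $t$ with $f^{-t}(e)\subset\Gamma$ form a finite interval, possibly empty. The depth of $f^{-t}(e)$ is the distance from $t$ to the nearer end of this interval. This has two consequences.
\begin{itemize}
\item[(A)] An $f$-orbit of veering edges contains at most two edges of $\Gamma$ of each depth. The total length of its edges in $\Gamma$ is at most $2/(1-K^{-1})=28$.
\item[(B)] If an edge $e$ of $\Gamma$ has length less than $1$, then $f(e)$ is an edge of $\Gamma$ and is at most $K$ times as long as $e$.
\end{itemize}
We show that $s$ is small when $E$ is large, and that $f$ is a normal generator when $s$ is small.

\subsection{Finding a short loop}

\begin{lem}\label{lem:essential}
If $\Delta$ is a triangle of $\Sigma_0$ and $t\ge4m$, then $Y_{tV}(\Delta)$ contains a noncontractible loop. So does the union of the triangles of $\Sigma_{-t}$ in the past of $\Delta$.
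\end{lem}

\begin{proof}
The second statement follows from the first by reversing the flip sequence and replacing $f$ by $f^{-1}$. For the first, lift the triangulations and flips to the universal cover $\widetilde S$, and define futures there in the same way. Let $\widetilde G$ have a vertex $(t,D)$ for each $t\in\Z$ and each triangle $D$ of $\widetilde\Sigma_t$, with an arrow to $(t+1,D')$ when $D'$ is in the future of $D$.

The futures of two adjacent triangles meet. Indeed, as long as their common edge survives, the triangle on a given side of it stays in the future of the original triangle on that side. When the edge is flipped, the two triangles along it have the same successors. It follows that $\widetilde G$ is connected as an undirected graph.

The group $\Pi$ of all lifts of all powers of $f$ acts freely on $\widetilde G$. The quotient $G'$ is $G$ with some arrows possibly repeated, so its diameter is less than $m$. Fix a lift $\widetilde\Delta$ of $\Delta$. Since $\widetilde G$ is connected, we obtain a surjection $\pi_1(G',\Delta)\to\Pi$. The group $\Pi$ contains $\pi_1(S)$ and so is not abelian. By Lemma \ref{lem:generate}, two closed walks at $\Delta$ of length less than $2m$ have noncommuting images $\xi,\eta\in\Pi$.

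Let $u<4m$ be the sum of their lengths. Then $\xi\eta\widetilde\Delta$ and $\eta\xi\widetilde\Delta$ are triangles of $\widetilde\Sigma_u$ in the future of $\widetilde\Delta$, and they differ by a nontrivial deck transformation. The union of the triangles of $\widetilde\Sigma_u$ in that future is connected, since it grows from $\widetilde\Delta$ by adding adjacent triangles. A path in it between corresponding points of $\xi\eta\widetilde\Delta$ and $\eta\xi\widetilde\Delta$ projects to a noncontractible loop in $Y_{uV}(\Delta)\subset Y_{tV}(\Delta)$.
\end{proof}

\begin{prop}\label{prop:short}
We have $E\le 8m+42m/s$.
\end{prop}

\begin{proof}
We may assume $E>8m$. Choose triangles $\Delta$ of $\Sigma_0$ and $\Delta'$ of $\Sigma_{E-1}$ with $\Delta'$ not in the future of $\Delta$. For $4m\le t\le E-1-4m$, let $Y=Y_{tV}(\Delta)$, and let $Y'$ be the union of the other closed triangles of $\Sigma_t$. Every triangle of $\Sigma_t$ in the past of $\Delta'$ lies in $Y'$. So both $Y$ and $Y'$ contain noncontractible loops, by Lemma \ref{lem:essential}.

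The frontier $B_t=Y\cap Y'$ must then contain one too. Otherwise the graph $B_t$ would lie in the interior of a union of disjoint closed disks. The complement of these disks is connected and misses $B_t$, so either $Y$ or $Y'$ would lie in the disks.

Thus $f^{-t}(B_t)$ is a subgraph of $\Gamma$ of total length at least $s$, for each of $E-8m$ values of $t$. By Lemma \ref{lem:growth}, at most $3m/2$ different edges occur in the graphs $B_t$. By (A), each contributes at most $28$ to the sum of the lengths of the $f^{-t}(B_t)$. Hence $(E-8m)s\le42m$.
\end{proof}

\subsection{Short loops and normal generation}
For a path or subgraph $\alpha$ of $\Gamma$, let $|\alpha|$ be its length divided by $s$. Thus noncontractible loops satisfy $|\alpha|\ge1$.

Let $\alpha,\beta\colon S^1\to\Gamma$ be closed edge paths homotopic to essential simple closed curves. A \textit{meeting} is a pair $(x,y)$ with $\alpha(x)=\beta(y)$. Two meetings $(x,y)$ and $(x',y')$ are \textit{equivalent} if there are paths in $S^1$ from $x$ to $x'$ and from $y$ to $y'$ whose images under $\alpha$ and $\beta$ are homotopic in $S$ rel endpoints.

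There are at least $i(\alpha,\beta)$ equivalence classes. To see this, note that a class determines a $\pi_1(S)$-orbit of pairs consisting of a lift of $\alpha$ and a lift of $\beta$ to $\widetilde S$. There are $i(\alpha,\beta)$ orbits of pairs with linked endpoints at infinity, and two linked lifts must meet.

\begin{lem}\label{lem:meet}
Let $\alpha$ and $\beta$ be as above.
\begin{enumerate}
\item If $|\alpha|+|\beta|<3$, then $i(\alpha,\beta)\le2$.
\item Suppose that $\alpha,\beta$ are embedded and $i(\alpha,\beta)\ge2$. Then at least two components of $\beta\setminus\alpha$ are arcs with inequivalent endpoints, and each such arc $b$ satisfies $|b|\ge1-|\alpha|/2$. In particular,
$|\alpha\cap\beta|\le|\alpha|+|\beta|-2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Three pairwise inequivalent meetings would cut each of $\alpha,\beta$ into three possibly degenerate arcs, one for each pair of meetings. Matching these arcs gives three noncontractible loops of total length $|\alpha|+|\beta|$, which is impossible.

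(2) Points in the same component of $\alpha\cap\beta$ are equivalent, and the class changes at least twice as we go around $\beta$. An arc $b$ with inequivalent endpoints forms a noncontractible loop with the shorter arc of $\alpha$ between these endpoints.
\end{proof}

\begin{prop}\label{prop:generator}
If $g\ge3$ and $s<5/6$, then $f$ is a normal generator.
\end{prop}

\begin{proof}
By (B), if $\alpha$ is a closed edge path with $|\alpha|\le6/5$, then $f(\alpha)$ is a closed edge path with $|f(\alpha)|\le K|\alpha|$. We will use the inequalities
$$K^2<\tfrac65,\qquad \tfrac12(K+K^3)<\tfrac65,\qquad K+K^2-2<\tfrac14 .$$

We first find an embedded noncontractible loop $u\subset\Gamma$ with
\begin{equation}\label{eq:u}
|u|\le K\qquad\text{and}\qquad i(u,f(u))\le1 .
\end{equation}
Let $c$ be a shortest noncontractible loop in $\Gamma$. It is embedded and $|c|=1$. If $i(c,f(c))\le1$, take $u=c$. Otherwise Lemma \ref{lem:meet}(2) gives an arc $b\subset f(c)$ with $|b|\ge1/2$, with interior disjoint from $c$, and with inequivalent endpoints. These endpoints divide $c$ into arcs $a,a'$ and $f(c)$ into arcs $b,b'$. Since $b\subset f(a)\cup f(a')$, we may assume $|b\cap f(a)|\ge1/4$.

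Put $u=a\cup b$. This loop is embedded and noncontractible. The loop formed by $a'$ and $b'$ is also noncontractible, so $|u|\le|c|+|f(c)|-1\le K$. Moreover
$$|u\cap f(u)|\ge|b\cap f(a)|\ge\tfrac14>K+K^2-2\ge|u|+|f(u)|-2 .$$
Lemma \ref{lem:meet}(2) now gives \eqref{eq:u}.

Write $u_j=f^j(u)$ for $j=0,1,2$. These curves are pairwise nonisotopic because $f$ is pseudo-Anosov. By Lemma \ref{lem:LM} and \eqref{eq:u}, we are done unless the $u_j$ are nonseparating and homologous up to sign, with $i(u_0,u_1)=i(u_1,u_2)=0$. Assume this. Then $i(u_0,u_2)$ is even, and it is at most $2$ since $|u_0|+|u_2|\le K+K^3<3$.

\textbf{Case 1.} Suppose $i(u_0,u_2)=0$. Disjoint representatives $v_0,v_1,v_2$ cut $S$ into three pieces of positive genus. Let $A$ be the piece bounded by $v_0$ and $v_1$. Choose a homeomorphism $f'$ isotopic to $f$ with $f'(v_0)=v_1$ and $f'(v_1)=v_2$. Then $f'(A)$ is one of the two sides of $v_1\cup v_2$. The side containing $A$ has larger genus than $A$, so $f'(A)$ is the other side. Take two curves $z,z'$ in the interior of $A$ that cross once. The curve $f'(z)$ misses both, so $z$ satisfies Lemma \ref{lem:LM}(2).

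\textbf{Case 2.} Suppose $i(u_0,u_2)=2$. For a path in $S$ transverse to the dual graph of $\Gamma$, define its \textit{weight} by adding $|e|$ for each crossing with the edge dual to $e$. A loop of weight $w$ is homotopic to a closed edge path $\alpha$ with $|\alpha|=w$.

Perturb $u_0,u_2$ to transverse simple closed curves of weights $|u_0|,|u_2|$. As long as they form a bigon, remove an innermost one by pushing its heavier side across to run parallel to the other side. No weight increases. We end with representatives $v_0,v_2$ that meet twice and have total weight at most $K+K^3$. Choose a representative $v_1$ of $u_1$ disjoint from both \cite[Lemma 3.3]{FM}.

Cut $S$ along $v_1$, creating boundary circles $\partial_+$ and $\partial_-$. The curve $v_0$ separates the result into pieces $A_\pm\supset\partial_\pm$, and $v_2$ separates it into pieces $A'_\pm\supset\partial_\pm$. Each of $A_+\cap A'_-$ and $A_-\cap A'_+$ has a single boundary circle, made of an arc of $v_0$ and an arc of $v_2$. Neither is a disk, as there are no bigons. So these two circles are essential separating curves in $S$.

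Together the two circles use each of the four arcs once. Hence one of them is homotopic to a closed edge path $\alpha$ with $|\alpha|\le(K+K^3)/2<6/5$. Then $|\alpha|+|f(\alpha)|<3$, so $i(\alpha,f(\alpha))\le2$ by Lemma \ref{lem:meet}(1), and Lemma \ref{lem:LM}(3) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:normal}]
By \eqref{eq:m}, $m\le12(g-1)$. If $g\ge3$, then $s\ge5/6$ by Proposition \ref{prop:generator}. Proposition \ref{prop:short} gives
$$E+3m/2\le(8+50.4+1.5)\,m<720(g-1).$$
If $g=2$, Wielandt's bound gives $E+3m/2\le122+18<720$. In both cases we conclude by Proposition \ref{prop:criterion}.
\end{proof}

\section{Lower bound for fixed homology}

In this section $S$ may have punctures.

\begin{thm}\label{thm:lower}
For every pseudo-Anosov $f\in\Mod(S)$ and every field $\F$,
$$\el(f)\ge\frac{\kappa(f;\F)+1}{24000\,\chi(S)^2}.$$
\end{thm}

Let $\tau\ge1$ be the least size of a feedback set of $G$. We compare $\tau$ first with $\kappa(f;\F)$ and then with $E$.

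\begin{lem}\label{lem:feedback}
We have $\kappa(f;\F)\le2\tau$.
\end{lem}

\begin{proof}
The space $H^1(\bar S,P;\F)\cong H_1(\bar S\setminus P;\F)$ maps equivariantly onto $H_1(S;\F)$. The fixed space of a linear map $A$ has the same dimension as the cokernel of $A-1$, so this dimension cannot increase in a quotient. It therefore suffices to bound the fixed space in $H^1(\bar S,P;\F)$.

A class $\omega\in H^1(\bar S,P;\F)$ can be evaluated on oriented saddle connections. Say that $\omega$ \textit{vanishes on a triangle} if it vanishes on the three sides. This amounts to two linear conditions, since the three values sum to zero. If $\omega$ vanishes on the two triangles destroyed by a flip, then it vanishes on the two created. Hence an $f$-invariant class vanishes on a vertex $\Delta'$ of $G$ as soon as it vanishes on every $\Delta$ with $\Delta\to\Delta'$.

Let $X$ be a feedback set of size $\tau$, and order the other vertices so that all arrows among them point forward. By induction along this order, an invariant class that vanishes on $X$ vanishes on every triangle of $\Sigma_0$, and so is zero.
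\end{proof}

The next lemma is a simple form of the ball-growing method for feedback sets; compare \cite{Sey}.

\begin{lem}\label{lem:cut}
Let $r\ge1$ be an integer. From any digraph with $m$ vertices one can delete at most $m^2/r^2$ vertices so that each remaining strong component has diameter less than $3r$.
\end{lem}

\begin{proof}
We use induction on $m$. If the digraph is not strongly connected, treat its strong components separately. Otherwise we may assume that some vertex is at distance $3r$ from a vertex $x$. Let $X_j$ be the set of vertices at distance $j$ from $x$, and choose $r\le j<2r$ with $|X_j|\le m/r$. Put $A=\bigcup_{i<j}X_i$ and $B=\bigcup_{i>j}X_i$. Both have at least $r$ vertices, so $|A|^2+|B|^2\le(m-r)m$.

There is no arrow from $A$ to $B$, so once $X_j$ is deleted each strong component lies in $A$ or in $B$. Apply the induction hypothesis to $A$ and $B$. In all we delete at most $m/r+(m-r)m/r^2=m^2/r^2$ vertices.
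\end{proof}

\begin{prop}\label{prop:exponent}
A primitive digraph with $m$ vertices whose smallest feedback set has size $\tau$ has exponent at most $213\,m^2/\tau$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:cut} with $r=\lceil m\sqrt{2/\tau}\,\rceil\le(1+\sqrt2)m/\sqrt\tau$. At most $\tau/2$ vertices are deleted. Let $C_1,C_2,\dots$ be the remaining strong components that contain a cycle, with periods $p_1,p_2,\dots$. The deleted vertices and a smallest cyclic class from each $C_i$ together form a feedback set. Hence $\sum_i|C_i|/p_i\ge\tau/2$, and some component $C$ has period $p\le2m/\tau$.

Fix $v\in C$. By Lemma \ref{lem:generate}, the closed walks in $C$ at $v$ of positive length less than $6r$ have lengths with greatest common divisor $p$. Let $a$ be one of these lengths. Every multiple of $p$ is congruent modulo $a$ to a sum of fewer than $a$ of these lengths. Adding copies of $a$, we see that every multiple of $p$ that is at least $36r^2$ is the length of a closed walk at $v$.

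Now let $x,y$ be vertices of the original digraph, and put $t=m+mp+36r^2$. There is a walk from $x$ to $v$ of some length $t_1<m$. By primitivity there is a walk from $v$ to $y$ of length congruent to $t-t_1$ modulo $p$. A shortest such walk never visits a vertex at two times congruent modulo $p$, so its length $t_2$ is less than $mp$. Inserting a closed walk at $v$ of length $t-t_1-t_2$ gives a walk from $x$ to $y$ of length $t$. Finally, since $\tau\le m$,
$$t\le\bigl(1+2+36(1+\sqrt2)^2\bigr)m^2/\tau\le213\,m^2/\tau .$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Lemma \ref{lem:feedback} gives $\kappa(f;\F)+1\le3\tau$. By Proposition \ref{prop:exponent} and \eqref{eq:m},
$$E+\frac{3m}2\le\frac{215\,m^2}{\tau}\le\frac{215\cdot36\cdot3\,\chi(S)^2}{\kappa(f;\F)+1}.$$
As $215\cdot36\cdot3<24000$, Proposition \ref{prop:criterion} finishes the proof.
\end{proof}

\subsection*{Remark}
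For $n\ge1$, a pure mapping class fixes the $(n-1)$-dimensional span of the loops about the punctures. Theorem \ref{thm:lower} therefore gives
$$L_{\C}(\PMod(S_{g,n}))\ge\frac{n}{24000\,(2g-2+n)^2}.$$
Up to constants, this contains the lower bounds of \cite{BS} for pure braid groups and pure mapping class groups. We do not determine the best constants, here or in Theorem \ref{thm:normal}.

\section{Upper bound for fixed homology}

We use the following theorem of Fathi \cite{Fat}, which builds on work of Long and Morton \cite{LoM}.

\begin{thm}[Fathi]\label{thm:Fathi}
Let $h\in\Mod(S_g)$, and let $c$ be an essential simple closed curve whose orbit fills, that is, every essential simple closed curve has positive intersection number with some $h^j(c)$. Let $T_c$ be the Dehn twist about $c$. Then $T_c^qh$ is pseudo-Anosov for all but finitely many $q\in\Z$.
\end{thm}

\begin{prop}\label{prop:example}
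Let $\epsilon\in\{0,1\}$ and $d\ge1$, and let $N,b\ge3$ be coprime. Put $g=\epsilon+dN+b$. Then there is a pseudo-Anosov $f\in\Mod(S_g)$ with $\kappa(f;\F)\ge2d$ for every field $\F$ and
$$\el(f)\le\frac1{Nb-N-b}.$$
\end{prop}

\begin{proof}
\textbf{Step 1: the surface.} Put $L=N+b$, and start with the annulus $(\R/L\Z)\times[-1,1]$. If $\epsilon=0$, collapse each boundary circle to a point. If $\epsilon=1$, identify $(x,-1)$ with $(x,1)$. Remove the $L$ open disks of radius $1/4$ centered at the points $(x,0)$ with $x\in\Z/L\Z$, and call the result $F$.

Choose $a$ with $aN\equiv1\pmod L$, and let $\rho(x,y)=(x+a,y)$. Let $\partial_j$ be the boundary circle about $(ja,0)$. Thus $\rho(\partial_j)=\partial_{j+1}$, and $\partial_0,\partial_N$ are centered at $x=0,1$. Let $U$ be the part of $F$ in $[-\frac13,\frac43]\times[-\frac12,\frac12]$ if $\epsilon=0$, and the part in $[-\frac13,\frac43]\times[-1,1]$ if $\epsilon=1$. Then:
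\begin{itemize}
\item[(a)] $\rho^j(U)\cap U=\emptyset$ unless $j\equiv0,\pm N\pmod L$.
\item[(b)] $F$ is cut into disks by disjoint arcs, each lying in some $\rho^j(U)$. We may take the arcs along $y=0$, together with those along $x\in\Z$ if $\epsilon=1$.
\end{itemize}

Let $\sigma$ be a half twist supported in $U$ that exchanges $\partial_0$ and $\partial_N$ by translations. Then $h=\sigma\rho$ permutes the boundary circles by translations, in the two cycles $(\partial_0,\dots,\partial_{N-1})$ and $(\partial_N,\dots,\partial_{L-1})$. Glue to $\partial_j$ a surface $Z_j$ with one boundary circle, of genus $d$ for $0\le j<N$ and of genus one for $N\le j<L$. The result is $S_g$. Extend $h$ over the $Z_j$ so that $h^N$ is the identity on $Z_0$. Put $W=U\cup Z_0\cup Z_N$.

\textbf{Step 2: no essential curve can be isotoped off each $h^j(W)$.} Suppose that $\gamma$ can. Each $Z_i$ lies in some $h^j(W)$. So every $h^j(\gamma)$ can be isotoped off $W$ and off all the $Z_i$, hence into $F\setminus U$. Curves in $F$ that are isotopic in $S_g$ are isotopic in $F$, so we may work with isotopy classes in $F$. There $\sigma$ fixes each $h^j(\gamma)$, and by induction $h^j(\gamma)=\rho^j(\gamma)$ for $j\ge0$. Hence $\gamma$ can be isotoped off each $\rho^j(U)$. It then has intersection number zero with every arc in (b), and so is contractible. This is a contradiction.

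\textbf{Step 3: some separating curve $c\subset W$ has a filling $h$-orbit.} Let $\psi$ be supported in $W$ and pseudo-Anosov there, with attracting measured lamination $\lambda$. The separating curves $c_l=\psi^l(\partial_0)$ converge projectively to $\lambda$. Suppose that for each $l$ some essential curve $\gamma_l$ has $i(\gamma_l,h^j(c_l))=0$ for all $j$. A projective limit point $\mu$ of the $\gamma_l$ satisfies $i(\mu,h^j(\lambda))=0$ for all $j$.

Let $\mu_0$ be a minimal component of $\mu$. If it is a closed curve, call it $\gamma$. Otherwise let $\gamma$ be a boundary curve of the subsurface filled by $\mu_0$. This subsurface is proper, because $i(\mu_0,\lambda)=0$ and $\lambda$ does not fill $S_g$. Each $h^j(\lambda)$ is minimal, so its support is equal to or disjoint from that of $\mu_0$. In either case $i(\gamma,h^j(\lambda))=0$. Since $h^j(\lambda)$ fills $h^j(W)$, this contradicts Step 2. So we may take $c=c_l$ for some $l$.

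\textbf{Step 4: the estimates.} By Theorem \ref{thm:Fathi}, some $f=T_c^qh$ is pseudo-Anosov. As $c$ separates, $f$ and $h$ agree on homology. The classes $\sum_{j=0}^{N-1}h_*^j(z)$ with $z\in H_1(Z_0;\F)$ form a fixed subspace of dimension $2d$.

Represent $f$ by the homeomorphism $T_c^qh$, with the twist supported in $W$. A point of $W$ has the same first return time to $W$ under $f$ as under $h$. This time is $N$ on $Z_0$ and $b$ on $Z_N$. On $U$ it equals the first return time to $U$ under $\rho$, because $\sigma$ is supported in $U$. Since $\rho^L$ is the identity, (a) shows that this time is $N$, $b$ or $N+b$.

So for $t>0$, the set $f^t(W)$ can meet $W$ only if $t$ is a nonnegative integer combination of $N$ and $b$. As $N$ and $b$ are coprime, $t=Nb-N-b$ is not such a combination. For this $t$ we have $d_{\C}(c,f^t(c))\le1$, and therefore $\el(f)\le1/t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:homology}]
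The lower bound is Theorem \ref{thm:lower}. For the upper bound, put $d=k+1$. If $g<8d$, then \eqref{eq:BS} gives
$$L_{\C}(k,g)\le L_{\C}(\I_g)\le D/g\le8Dd/g^2$$
for a universal constant $D$.

If $g\ge8d$, let $N$ be the power of two with $g/(4d)<N\le g/(2d)$, so that $N\ge4$. Choose $\epsilon\in\{0,1\}$ with $g-\epsilon$ odd, and put $b=g-\epsilon-dN$. Then $b$ is odd, hence coprime to $N$, and $b\ge g/2-1\ge3g/8\ge3$. Thus
$$Nb-N-b\ge\frac5{12}Nb\ge\frac{5g^2}{128\,d},$$
and Proposition \ref{prop:example} gives $L_{\C}(k,g)\le26(k+1)/g^2$.
\end{proof}

\section{Fibered cones}

The integer $V$ in Theorem \ref{thm:veering} is the number of tetrahedra in the veering triangulation of the mapping torus of $f$ with its singular orbits removed. Each flip creates exactly one edge, so $V$ is also the number of $f$-orbits of veering edges.

\begin{thm}\label{thm:V}
Let $f\in\Mod(S_g)$ be pseudo-Anosov. If $g>V\lceil14\log(34V)\rceil$, then $f$ is a normal generator.
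\end{thm}

\begin{proof}
Put $j=\lceil14\log(34V)\rceil$, and use the notation of Section \ref{sec:normal}. Let $\Gamma'$ be obtained from $\Gamma$ by deleting the edges of depth less than $j$. By (A), at most $2jV<2g$ edges are deleted, so $H_1(\Gamma';\R)$ has codimension less than $2g$ in $H_1(\Gamma;\R)$. The latter space maps onto $H_1(S_g;\R)$. Hence $\Gamma'$ contains an embedded noncontractible loop. Since $14\log K>1$, property (A) bounds the total length of $\Gamma'$ by
$$2V\sum_{i\ge j}K^{-i}=28VK^{-j}\le\frac{28}{34}<\frac56 .$$
So $s<5/6$. The hypothesis forces $g\ge3$, and Proposition \ref{prop:generator} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
All monodromies in a fibered cone have the same suspension flow, up to isotopy and reparametrization \cite{Fri}. They also determine the same veering triangulation of the complement of its singular orbits (see \cite{Agol} and \cite[Section 2]{MT}). So $V$ is constant on the cone. The Thurston norm of $M$ is a norm, so only finitely many primitive classes in the cone have a fiber of genus at most $V\lceil14\log(34V)\rceil$. Theorem \ref{thm:V} applies to all the others.
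\end{proof}

\end{document}
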